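\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[hyperbolic spaces]{A synthetic characterization of the hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the real, complex, quaternionic and Cayley hyperbolic spaces are determined, among all pinched negatively curved Hadamard manifolds of bounded geometry, by the renormalized lengths of their complete geodesics, that is, by the cross ratio at infinity. We assume no group action, no asymptotic condition, and nothing about the size of the curvature bounds. Marked length spectrum rigidity follows for quotients with full limit set, including those of infinite volume.
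\end{abstract}

\maketitle

\section{Introduction}

In this paper we characterize the negatively curved symmetric spaces by the lengths of their complete geodesics. By a ``pinched manifold'' we mean a complete Riemannian manifold whose sectional curvatures lie in some interval $[-\beta^2,-\alpha^2]$, $\alpha>0$, and for which each covariant derivative of the curvature tensor is bounded. Every cover of a closed negatively curved manifold is an example.

Let $M$ be a simply connected pinched manifold with ideal boundary $\partial M$. Choose a Busemann function $b_\theta$ for each $\theta\in\partial M$, and for $\theta\neq\eta$ put
$$\ell(\theta,\eta)=\min_M\,(b_\theta+b_\eta).$$
This is the signed length that the horospheres $b_\theta=0$ and $b_\eta=0$ cut from the geodesic joining $\theta$ to $\eta$. The \emph{cross ratio}
$$\ell(\theta,\eta)+\ell(\theta',\eta')-\ell(\theta,\eta')-\ell(\theta',\eta)$$
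of four distinct points does not depend on the choices. A homeomorphism between two ideal boundaries is \emph{M\"obius} if it preserves cross ratios.

\begin{theorem}\label{main}
Let $X$ be a rank one symmetric space of noncompact type of dimension $n\geq3$, and let $M$ be a simply connected pinched manifold. Then every M\"obius homeomorphism $\partial M\to\partial X$ is induced by an isometry $M\to X$.
\end{theorem}

Two cases of this are classical. Bourdon \cite{Bo} treated the case where the curvature of $M$ never exceeds the maximal curvature of $X$; his theorem applies even to singular spaces. Hamenst\"adt \cite{Ha} treated the case where the map is equivariant under a cocompact group, using the minimal entropy theorem of Besson, Courtois and Gallot \cite{BCG}. For two general negatively curved spaces, Biswas showed that a M\"obius map extends to a map preserving distances up to an additive constant \cite{Bi1}. He obtained an isometry for surfaces \cite{Bi2} (which is why we take $n\geq 3$) and for compactly supported deformations of a metric \cite{Bi3}.

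Our starting point was Croke's note \cite{Cr1}. There Crofton's formula is used to show that a surface of finite area on which almost every two geodesics meet exactly once is a hemisphere. Croke identifies Bangert's theorem \cite{Ba}, which recognizes the hemisphere from the lengths of its complete geodesics, as the nearest statement in higher dimensions, and he asks about the Euclidean plane, where the area is infinite and his integrals diverge. We do not take up the Euclidean question. Theorem \ref{main} is the corresponding statement in negative curvature, in all higher dimensions. (On a surface the cross ratio carries the same information as Crofton's measure on geodesics.) Here infinite volume is a serious obstacle, since every domain has boundary area at least comparable to its volume. Our proof makes no comparison of volumes, and so it also gives the following.

\begin{corollary}\label{mls}
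Let $X$ be as above and let $\Gamma$ be a discrete torsion free group of isometries of $X$ whose limit set is $\partial X$. Let $Y$ be a pinched manifold, and $Y\to\Gamma\backslash X$ a homotopy equivalence that lifts to a quasi-isometry of the universal covers. If corresponding closed geodesics have equal lengths, then the map is homotopic to an isometry.
\end{corollary}

For closed manifolds this is Hamenst\"adt's theorem, now with a proof that does not use \cite{BCG}. The corollary also covers infinite regular covers (other than the universal cover) of closed locally symmetric manifolds, and doubly degenerate hyperbolic $3$-manifolds.

Our argument uses the symmetry of $X$ throughout, and it does not answer the general question studied in \cite{Bo,Bi1}:

\begin{question}
Is every M\"obius homeomorphism between the boundaries of two simply connected pinched manifolds induced by an isometry?
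\end{question}

A positive answer would extend the marked length spectrum rigidity theorem of Otal \cite{Ot1} and Croke \cite{Cr2} to all dimensions.

The proof of Theorem \ref{main} goes as follows. A M\"obius map gives a conjugacy of the geodesic flows, which we show is smooth. The Killing fields of $X$ then give first integrals on $M$, and by an estimate of Paternain and Salo these are polynomials in the velocity. We need them to be linear. An algebraic argument, together with Poincar\'e recurrence, shows that $M$ looks like $X$ most of the time along a random walk. This forces an integral of higher degree to grow faster than any Killing field of $X$.

\section{Proofs}

We scale both metrics so that the maximal curvature of $X$ is $-1$. Since the boundaries are homeomorphic, $\dim M=n$. We write $SM$ for the unit tangent bundle, with the Sasaki metric, and $\pi$ for the projection to $M$.

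Let $G=KAN$ be the identity component of the isometry group of $X$, where $K$ is the stabilizer of $o\in X$ and $A=\{a_t\}$ translates a geodesic through $o$ at unit speed. We use the standard horospherical model (see \cite{CDKR}). The Lie algebra of $N$ is $\fn=\fv\oplus\fz$, with $\fz=[\fv,\fv]$ central (and zero for real hyperbolic space). We use exponential coordinates $(y,z)$ on $N$, and let $\delta_t(y,z)=(e^ty,e^{2t}z)$. Then $X=N\times\R$, with $o=(1,0)$ and metric at $(\eta,t)$ given by
\begin{equation}\label{metric}
dt^2+q(\delta_{-t}\,\eta^{-1}d\eta),
\end{equation}
where $q$ is a positive quadratic form on $\fn$ for which $\fv\perp\fz$. The boundary is $N\cup\{\infty\}$. We denote Busemann functions of $X$ by $B_\theta$. If they are normalized by $B_\infty=-t$ and $\ell(\infty,\eta)=0$, then for suitable Euclidean norms on $\fv$ and $\fz$,
\begin{equation}\label{gauge}
\ell(\eta',\eta)=2\log\|\eta'^{-1}\eta\|,\qquad \|(y,z)\|=(|y|^4+|z|^2)^{1/4}.
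\end{equation}

In $M$ put $(\theta|\eta)_x=\frac12\big(b_\theta(x)+b_\eta(x)-\ell(\theta,\eta)\big)\geq0$. Comparison with constant curvature $-\alpha^2$ gives
\begin{equation}\label{angle}
\sin\tfrac12\angle_x(\theta,\eta)\leq e^{-\alpha(\theta|\eta)_x}.
\end{equation}
We also use the standard fact (the stable manifold theorem with uniform constants) that each covariant derivative of $\nabla b_\theta$ is bounded independently of $\theta$.

Call $(M,\Phi)$ an \emph{admissible pair} if $M$ is a simply connected pinched manifold and $\Phi:SM\to SX$ is a diffeomorphism that conjugates the geodesic flows, satisfies $\Phi(-v)=-\Phi(v)$, preserves the canonical contact forms, and has, together with its inverse, bounded derivatives of each positive order.

\begin{proposition}\label{smooth}
A M\"obius homeomorphism $\partial M\to\partial X$ gives an admissible pair $(M,\Phi)$ in which $\Phi$ takes each geodesic to the one with the corresponding endpoints.
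\end{proposition}

The construction of $\Phi$ is well known \cite{Ot2,Bi1}. So is the idea of using cross ratios as coordinates to prove regularity; see \cite{Ha,GR}, where this is done under regularity or bunching assumptions on the horospherical foliations.

\begin{proof}
Identify the two boundaries and start with Busemann functions that vanish at base points. The difference $D=\ell_M-\ell_X$ is symmetric and its alternating sums vanish. Hence $c(\theta)=\frac12(D(\theta,\eta)+D(\theta,\eta')-D(\eta,\eta'))$ is independent of $\eta,\eta'$, and $D(\theta,\eta)=c(\theta)+c(\eta)$. Replacing $b_\theta$ by $b_\theta-c(\theta)$ we get $\ell_M=\ell_X$.

For $v\in SM$ with endpoints $v_\pm$, let $\Phi v\in SX$ be the vector with the same endpoints and with $B_{v_+}(\pi\Phi v)=b_{v_+}(\pi v)$. The same equality then holds for $v_-$. So $\Phi$ is a homeomorphism that commutes with the flows and with $v\mapsto-v$, and it preserves the strong stable and unstable foliations. By Gromov hyperbolicity $\min_\pm(\theta|v_\pm)_{\pi v}$ is bounded, which says that $b_\theta(\pi v)$ is within a constant of $\max_\pm\big(\ell(\theta,v_\pm)-b_{v_\pm}(\pi v)\big)$. The same holds in $X$, so $|b_\theta(\pi v)-B_\theta(\pi\Phi v)|$ is bounded. Since $d(x,x')=\sup_\theta|b_\theta(x)-b_\theta(x')|$, we obtain
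\begin{equation}\label{rough}
|d(\pi\Phi v,\pi\Phi w)-d(\pi v,\pi w)|\leq C.
\end{equation}

We now show that $\Phi$ is smooth along the stable leaf of any $v_0$, with bounds independent of $v_0$. Choose the coordinates on $X$ so that $\Phi v_0=\partial_t$ at $o$, and add the same constants to $b_\theta$ and $B_\theta$ so that the normalization of \eqref{gauge} holds. For $x\in M$ let $\eta(x)\in N$ be the other endpoint of the geodesic through $x$ and $\infty$. Then $\Phi(-\nabla b_\infty(x))$ is the vector $\partial_t$ at $(\eta(x),-b_\infty(x))$, so we must bound the derivatives of $\eta(x)$. Let $x_s$ be the geodesic with initial vector $v_0$, and let $D_s$ be the disc about $x_s$, of a fixed small radius, in the horosphere $b_\infty=-s$. By \eqref{rough}, $\|\eta(x)\|\leq Ce^s$ on $D_s$.

Let $\epsilon$ be a unit vector in $\fv$ or in $\fz$, and put $j=1$ or $j=2$ accordingly. For large $T$ put
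$$\theta=\delta_T\epsilon\in N,\qquad h=b_\theta-b_\infty-2T.$$
Since $b_{\eta(x)}(x)=-b_\infty(x)$, formula \eqref{gauge} gives
\begin{equation}\label{h}
h(x)=2\log\|\epsilon^{-1}\delta_{-T}\eta(x)\|+2(\theta|\eta(x))_x .
\end{equation}
For $\eta=(y,z)$ near the identity,
\begin{equation}\label{taylor}
2\log\|\epsilon^{-1}\eta\|=
\begin{cases}
-2\langle\epsilon,y\rangle+O(\|\eta\|^2)& (j=1),\\
-\langle\epsilon,z\rangle+O(\|\eta\|^4)& (j=2).
\end{cases}
\end{equation}
By \eqref{h} we have $h(x_s)\geq0$, that is, $(\theta|\infty)_{x_s}\geq T-s$. So by \eqref{angle}, $\nabla h$ tends to zero on any ball of fixed radius about $x_s$ as $T-s\to\infty$. By interpolation its derivatives do too. The sine of $\frac12\angle_x(\theta,\eta(x))$ is $(1-|\nabla h|^2/4)^{1/2}$, so \eqref{angle} bounds the last term of \eqref{h} by $C|\nabla h|^2$. Also $\langle\nabla h,\nabla b_\infty\rangle=-|\nabla h|^2/2$, so $\nabla h$ is controlled by its component tangent to $D_s$. Writing $\nu_s=\|h\|_{C^k(D_s)}$, $k\geq1$, we conclude that $\nu_s\to0$ as $T-s\to\infty$, and that for $T-s$ large
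\begin{equation}\label{czero}
\|h\|_{C^0(D_s)}\leq Ce^{-j(T-s)}+C\nu_s^2 .
\end{equation}

The function $h$ is constant along the vector field
$$-\tfrac12(\nabla b_\theta+\nabla b_\infty)=-\nabla b_\infty-\tfrac12\nabla h.$$
Fix $\tau$ with $e^{-\alpha\tau}=1/4$. The time $\tau$ flow of $-\nabla b_\infty$ contracts horospheres by at least this factor. So for $T-s$ large, the flow lines of the field above define a map $\psi:D_s\to D_{s+\tau}$ with $\|d\psi\|\leq1/2$, with bounded higher derivatives, and with $h=h\circ\psi$ on $D_s$. The chain rule and interpolation give
$$\nu_s\leq2^{-k}\nu_{s+\tau}+C_k\|h\|_{C^{k-1}(D_{s+\tau})}
\leq2^{1-k}\nu_{s+\tau}+C'_k\|h\|_{C^0(D_{s+\tau})}.$$
By \eqref{czero} there is then a large constant $L_k$ such that
$$\nu_s\leq2^{2-k}\nu_{s+\tau}+C''_ke^{-j(T-s)}\qquad\text{when } T-s\geq L_k.$$
Take any $k$ with $2^{2-k}e^{2\tau}\leq1/2$. The numbers $\tilde\nu_s=e^{j(T-s)}\nu_s$ satisfy $\tilde\nu_s\leq\frac12\tilde\nu_{s+\tau}+C''_k$, and they are bounded at the first multiple $s$ of $\tau$ for which $T-s<L_k$. Hence $e^{jT}h$ is bounded in $C^k(D_0)$, uniformly in $T$ and $v_0$. In particular the last term of \eqref{h} is $O(e^{-2jT})$ on $D_0$. By \eqref{taylor}, $e^{jT}h$ converges as $T\to\infty$ to the coordinate $-2\langle\epsilon,y\rangle$ or $-\langle\epsilon,z\rangle$ of $\eta(x)$. Since $k$ is arbitrarily large, $\eta(x)$ is smooth with uniform bounds.

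Thus $\Phi$ is uniformly smooth along weak stable leaves, and by symmetry along unstable leaves. Journ\'e's lemma \cite{Jo} says that a function which is uniformly smooth along two continuous transverse foliations with uniformly smooth leaves is smooth. So $\Phi$ is smooth. It preserves the flow and the stable and unstable bundles, hence the contact form, hence the volume. As $d\Phi$ is bounded, so is its inverse. Therefore $\Phi^{-1}$ is uniformly smooth along the stable, unstable and flow foliations of $SX$, which are smooth and $G$-invariant. Take a local frame $Y_i$ on $SX$, each member tangent to one of these foliations, and translate it by $G$. In normal coordinates on $SM$ the functions $Y_i^{2k}\Phi^{-1}$ are uniformly bounded. Interior estimates for the elliptic operators $\sum Y_i^{2k}$ now bound all derivatives of $\Phi^{-1}$, and hence those of $\Phi$.
\end{proof}

From now on $(M,\Phi)$ is any admissible pair. We regard each $\xi$ in the Lie algebra $\fg$ of $G$ as a Killing field on $X$, and put
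$$J_\xi(v)=\langle\xi,\Phi v\rangle .$$
This is an odd function on $SM$ that is constant along geodesics. Since $\|\Ad g\|\leq e^{2d(o,go)}$, we have
\begin{equation}\label{growth}
|\nabla^kJ_\xi(v)|\leq C_k\,e^{2d(o,\pi\Phi v)}\qquad(k\geq0).
\end{equation}
A function $u$ on $SM$ has an expansion $\sum u_l$ in spherical harmonics on the fibers. Its \emph{degree} is the supremum of the $l$ with $u_l\not\equiv0$.

\begin{proposition}\label{poly}
Each $J_\xi$ has finite degree.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the geodesic vector field. Theorem 1.1 of \cite{PS}, applied to large balls, says that for smooth compactly supported $u$ and all $\tau\geq1$, $m\geq1$,
\begin{equation}\label{carleman}
\sum_{l\geq m}l^{2\tau}\|u_l\|_{L^2}^2\leq\frac{(n+4)^2}{\alpha^2\tau}\sum_{l\geq m+1}l^{2\tau}\|(\mathcal Gu)_l\|_{L^2}^2 .
\end{equation}
Let $\rho=(1+d(x_0,\cdot)^2)^{1/2}$ for some $x_0\in M$, and $u=e^{-\lambda\rho}J_\xi$. The exponent in \eqref{growth} is independent of $k$, $\Phi$ is Lipschitz, and volume grows at most exponentially. So we can fix $\lambda$ for which all derivatives of $u$ are in $L^2$. By cutting off, \eqref{carleman} holds for this $u$, with both sides finite. Now $\mathcal Gu=-\lambda\,d\rho(v)\,u$, so $\|(\mathcal Gu)_l\|\leq\lambda(\|u_{l-1}\|+\|u_{l+1}\|)$. If $m\geq2\tau$, the right side of \eqref{carleman} is therefore at most $8(n+4)^2\lambda^2/(\alpha^2\tau)$ times the left side. For large $\tau$ both vanish.
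\end{proof}

We recall some facts about polynomial integrals. Identify $TM$ with $T^*M$ and let $H(\zeta)=\langle\zeta,\zeta\rangle$. Let $\cN$ be the set of nonzero complex vectors with $H(\zeta)=0$. A \emph{Killing tensor} of rank $m$ is a function $F$ on $T^*M$ that is a homogeneous polynomial of degree $m$ on each fiber and has Poisson bracket $\{F,H\}=0$. It vanishes on $\cN$ exactly when it is divisible by $H$, or equivalently when its trace free part $\sigma$ is zero. This $\sigma$ is a \emph{conformal Killing tensor}: it is trace free and $H$ divides $\{\sigma,H\}$.

For $n\geq3$ the conformal Killing equation has finite type \cite{Ea,BCEG}. In flat space its solutions are polynomials of degree at most $2m$, and in general $\nabla^{2m+1}\sigma$ is a universal linear expression in $\sigma,\dots,\nabla^{2m}\sigma$ with coefficients polynomial in the curvature and its derivatives. Put
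$$\|\sigma\|_x=\Big(\sum_{i\leq2m}|\nabla^i\sigma(x)|^2\Big)^{1/2}.$$
It follows that if $\sigma\not\equiv0$ then $\|\sigma\|_x$ never vanishes, and $\log\|\sigma\|_x$ is Lipschitz on $M$. The fibers of $\cN$ are irreducible, so a Killing tensor that vanishes on a nonempty open subset of $\cN$ is divisible by $H$. In particular, if $H$ divides a product of Killing tensors then it divides one of them.

For a polynomial $P$ on $\fg^*$ we have the function $P(J)$ on $SM$. Let $W_{k,j}$ be the space of those $P$ of degree at most $k$ for which $P(J)$ has degree at most $j$. The next proof uses Siegel's counting argument for meromorphic functions \cite{Si}, followed by a descent familiar from valuation theory.

\begin{proposition}\label{algebra}
If the action of $\xi\in\fg$ on polynomials preserves every $W_{k,j}$, then $J_\xi$ has degree at most one.
\end{proposition}

\begin{proof}
Let $\cA$ be the set of Killing tensors whose restriction to $SM$ has the form $P(J)$, and let $r=2n-2$. Given $F_1,\dots,F_r\in\cA$, let $\Lambda$ be the Pfaffian of the matrix $\{F_i,F_j\}$. It is again a Killing tensor. At a nonzero real or complex vector, the $dF_i$ descend to the quotient of $\ker dH$ by the Hamiltonian vector of $H$, a symplectic space of dimension $r$. So $\Lambda\neq0$ there exactly when $dF_1,\dots,dF_r,dH$ are independent. (At complex vectors, differentials are taken with respect to the real base coordinates and the holomorphic fiber coordinates, and independence is over $\C$.)

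We claim that the $F_i$ can be chosen so that $\Lambda$ does not vanish identically on $\cN$. Since $G$ is transitive on $SX$, we can find $r$ of the functions $J_\xi$ with independent differentials at a point of $SM$. By Proposition \ref{poly} they extend to elements of $\cA$, so there are choices with $\Lambda\not\equiv0$. Among these take one for which the highest power of $H$ dividing $\Lambda$ is least. Suppose that $H$ still divides $\Lambda$.

We first show that the $F_i$ satisfy an algebraic relation on $\cN$. Using a local orthonormal frame, parametrize an open part of $\cN$ by base coordinates $x$ and
$$\zeta=t\,(1-w\cdot w,\ i(1+w\cdot w),\ 2w),\qquad t\in\C\setminus\{0\},\quad w\in\C^{n-2}.$$
The Jacobian matrix of the $F_i$ in $(x,t,w)$ has maximal rank $s<r$, attained at some point $p$. By the constant rank theorem for formal power series, the Taylor series of all the $F_i$ at $p$ are power series in $s$ of the $F_i-F_i(p)$. Let $m$ bound the ranks of the $F_i$. For a polynomial $Q$ of degree at most $d$ in $r$ variables, the vanishing at $p$ of all derivatives of $Q(F_1,\dots,F_r)$ of order at most $5md$ is therefore $O(d^s)$ linear conditions. There are at least $d^r/r!$ coefficients, so for large $d$ some $Q\neq0$ satisfies these conditions. Now $Q(F)$ is a polynomial of degree at most $3md$ in $(t,w)$. Hence its $x$-derivatives of order at most $2md$ vanish on the entire fiber through $p$. Separating powers of $t$, the same is true of each homogeneous component of $Q(F)$. These components are Killing tensors of rank at most $md$, so by the finite type property they vanish on $\cN$.

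Thus there is a nonzero $Q$, homogeneous when the variables are weighted by the ranks of the $F_i$, such that $H$ divides $Q(F)$. We may take $Q$ real and of least weighted degree, and assume $\partial_1Q\neq0$. Then $H$ does not divide $(\partial_1Q)(F)$. Replace $F_1$ by $Q(F)/H\in\cA$. The new Pfaffian $\Lambda'$ satisfies
$$H\Lambda'=(\partial_1Q)(F)\,\Lambda .$$
So $\Lambda'$ is nonzero and contains one factor of $H$ fewer than $\Lambda$. This contradiction proves the claim.

Extend the functions $J_\xi$ to be homogeneous of degree one. The homogeneous extension of $\Phi$ is symplectic and preserves $H$, so they have the same Poisson brackets as on $X$. If $F\in\cA$ has rank $j$ and restricts to $P(J)$, then $\{J_\xi,F\}$ is homogeneous of degree $j$, has the parity of $j$, and restricts to $\pm(\xi\cdot P)(J)$. By hypothesis this restriction has degree at most $j$. So $\{J_\xi,F\}$ is a polynomial.

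Suppose that $J_\xi$ has degree $2l+1>1$. Then $E=H^lJ_\xi$ is a Killing tensor not divisible by $H$, while $\{E,F_i\}=H^l\{J_\xi,F_i\}$ vanishes on $\cN$. At a point of $\cN$ where $\Lambda\neq0$, the Hamiltonian vectors of $E$ and $H$ are both annihilated by the $2n-1$ independent covectors $dF_i,dH$. So $dE$ is a multiple of $dH$ there, and Euler's identity gives $E=0$. Thus $E$ vanishes on a nonempty open subset of $\cN$, which is impossible.
\end{proof}

\begin{proposition}\label{homog}
If $J_\xi$ has degree at most one for all $\xi\in\fa\oplus\fn$, then $\Phi$ is the differential of an isometry.
\end{proposition}

\begin{proof}
These $J_\xi$ are given by Killing fields of $M$. So $AN$ acts on $M$ by isometries and $\Phi$ is equivariant. As $\Phi$ is bi-Lipschitz, it preserves strong stable leaves, and the preimage of the field $\partial_t$ is a field $-\nabla b_\theta$. We use $x\mapsto\pi\Phi(-\nabla b_\theta(x))$ to identify $M$ equivariantly with $N\times\R$. Then $\Phi$ fixes $\pm\partial_t$, and the metric of $M$ has the form \eqref{metric} for some positive quadratic form $q'$.

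Consider a geodesic $(\eta(s),t(s))$ that is not vertical. At each end its distance to a suitably parametrized vertical geodesic tends to zero, and $\Phi$ preserves this property. So corresponding geodesics of $M$ and $X$ have the same limits
$$\eta_\pm=\lim_{s\to\pm\infty}\eta(s),\qquad c_\pm=\lim_{s\to\pm\infty}\big(t(s)+|s|\big).$$
They also have the same momentum $p=J|_\fn\in\fn^*$. If $\sharp$ and $|\cdot|$ denote the duality and norm defined by $q'$, conservation of momentum reads
$$\eta^{-1}\dot\eta=\delta_t\,(p\circ\Ad\eta\circ\delta_t)^\sharp,\qquad \dot t^2=1-|p\circ\Ad\eta\circ\delta_t|^2 .$$

Suppose first that $p\neq0$ vanishes on $\fz$, and write $p^\sharp=V+Z\in\fv\oplus\fz$. Then $p\circ\Ad\eta=p$. After a shift in $s$ we have $e^t|p|=1/\cosh s$ and $\eta^{-1}\dot\eta=e^{2t}V+e^{3t}Z$. Hence
$$c_++c_-=2\log\frac2{|p|},\qquad \eta_-^{-1}\eta_+=\exp\Big(\frac{2V}{|p|^2}+\frac{\pi Z}{2|p|^3}\Big).$$
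The same formulas hold for $q$, where $Z=0$. Comparing them for all such $p$ shows that $\fv$ and $\fz$ are $q'$-orthogonal and that $q'=q$ on $\fv$.

Now let $p\neq0$ vanish on $\fv$, and take a geodesic of $X$ in $\exp\fz\times\R$ with momentum $p$. Along the corresponding geodesic of $M$, the $\fv$-coordinate of $\eta$ satisfies $\dot y=e^{2t}Ly$ for a constant linear map $L$. Since $y(-\infty)=0$ and $e^{2t}$ is integrable, $y\equiv0$. So $e^{2t}|p|=1/\cosh2s$ and $c_++c_-=\log(2/|p|)$ in both spaces, which gives $q'=q$ on $\fz$.

Thus the two metrics agree. A parametrized geodesic is determined by $\eta_\pm$ and $c_+$, so $\Phi$ is the identity.
\end{proof}

Fix an admissible pair $\omega=(M,\Phi)$. Let $\Omega$ be the set of isometry classes of admissible pairs that satisfy the same bounds as $\omega$ on the curvature, on its derivatives, and on the derivatives of $\Phi^{\pm1}$. Fix $w_0\in S_oX$, and give each pair $(M',\Phi')$ the base point $\pi\Phi'^{-1}(w_0)$. A sequence of pairs converges if, in suitable normal coordinates at the base points, the metrics and the (homogeneously extended) maps converge smoothly on compact sets. By the Arzel\`a--Ascoli theorem $\Omega$ is compact and metrizable. The group $G$ acts continuously on it by $g(M',\Phi')=(M',g\circ\Phi')$, and fixes the pair $\omega_0=(X,\mathrm{id})$.

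For $R>0$ let $\mu_R$ be the distribution of $ka_tk'$, where $k,k'\in K$ and $t\in[R,R+1]$ are independent and uniformly distributed. It is absolutely continuous and $K$-bi-invariant, it is invariant under inversion, and its support generates $G$.

\begin{proposition}\label{stationary}
The only probability measure $\nu$ on $\Omega$ with $\mu_R*\nu=\nu$ is the point mass at $\omega_0$.
\end{proposition}

\begin{proof}
By a theorem of Furstenberg (\cite{Fu}, see also \cite{NZ}), such a measure on a compact metrizable $G$-space has the form $\int_Kk_*\lambda\,dk$, where $\lambda$ is a probability measure invariant under the stabilizer of $\infty$, and in particular under $AN$. So it suffices to show that $\lambda$ is concentrated at $\omega_0$.

The condition that $P(J)$ have degree at most $j$ is closed in the pair and in $P$. Hence $\dim W_{k,j}$ is upper semicontinuous on $\Omega$, and $W_{k,j}$ is continuous where its dimension is constant. Thus $W_{k,j}$ is a $G$-equivariant Borel map from $\Omega$ to a finite union of Grassmannians. A one parameter subgroup of $A$ or of $N$ acts on Pl\"ucker coordinates either diagonally, with positive eigenvalues, or unipotently. So each of its forward orbits in a Grassmannian converges to a fixed point, and every recurrent point is fixed. By Poincar\'e recurrence, for $\lambda$-almost every pair all the spaces $W_{k,j}$ are invariant under $AN$. By Propositions \ref{algebra} and \ref{homog} such a pair is $\omega_0$.
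\end{proof}

We need one fact about $X$ itself.

\begin{proposition}\label{model}
For each $m$ there is an $R_0$ such that, for $R\geq R_0$, every nonzero conformal Killing tensor $\sigma$ of rank $m$ on $X$ satisfies
$$\int_G\log\|\sigma\|_{ho}\,d\mu_R(h)\geq\log\|\sigma\|_o+(m-\tfrac14)R .$$
\end{proposition}

\begin{proof}
We first show that a conformal Killing tensor with $|\sigma(x)|\leq Ce^{m'd(o,x)}$, where $0\leq m'<m$, is zero. Take a totally geodesic plane of curvature $-1$, with unit disc coordinate $z$. The restriction of $\sigma$ to one of its null directions is a holomorphic tensor $f(z)\partial_z^m$, whose norm is comparable to $|f|(1-|z|)^{-m}$. The growth bound makes $f$ tend to zero at the unit circle, so $f=0$. Thus $\sigma$ vanishes on $\zeta=u+iw$ whenever $u,w$ is an orthonormal pair tangent to such a plane.

Let $\fg=\fk\oplus\fp$ be the Cartan decomposition at an arbitrary point, and fix such a pair $u,w\in\fp$. Then $\sigma$ vanishes on the orbit of $\zeta$ under the isotropy group, and hence under its complexification. The tangent space $[\fk_\C,\zeta]$ of this complex orbit is the orthogonal complement of the centralizer $\fp_\C^\zeta$. The vectors $u,w$ generate a copy of $\mathfrak{sl}_2$ in which $\zeta$ is nilpotent and $\ad u$ has eigenvalues $0,\pm1$. The eigenvalues of $\ad u$ on $\fg_\C$ are integers, so all irreducible summands of $\fg_\C$ have odd dimension, and $\dim\fg_\C^\zeta=\dim\fg_\C^u$. As in \cite{KR}, $\dim\fk_\C^v-\dim\fp_\C^v$ is the same for all $v\in\fp_\C$, because the two maps that $\ad v$ induces between $\fk_\C$ and $\fp_\C$ are transposes up to sign. Hence $\dim\fp_\C^\zeta=\dim\fp_\C^u=1$. The orbit is therefore open in the null cone, and $\sigma=0$.

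The conformal Killing tensors of rank $m$ form a finite dimensional representation of $G$, with the $K$-invariant norm $\|\sigma\|_o$, and $\|\sigma\|_{ho}=\|h^{-1}\sigma\|_o$. Let $\Pi$ be the spectral projection onto the eigenspaces on which $a_t$ acts by $e^{ct}$ with $c\geq m$. If $\Pi k\sigma=0$ for all $k\in K$, then $\sigma$ satisfies a growth bound as above and so vanishes. For $\|\sigma\|_o=1$ the analytic function $k\mapsto\Pi k\sigma$ on the connected group $K$ is thus nonzero almost everywhere. By compactness of the unit sphere, for each $\varepsilon>0$ there is a $\delta>0$, independent of $\sigma$, such that $\|\Pi k\sigma\|_o\geq\delta$ outside a set of $k$ of measure $\varepsilon$. For $t\geq0$ we have $\|a_tk\sigma\|_o\geq C^{-1}\delta e^{mt}$ outside that set, and $\|a_tk\sigma\|_o\geq C^{-1}e^{-Ct}$ for all $k$. The proposition follows on taking $\varepsilon$ small and then $R$ large.
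\end{proof}

We now prove Theorem \ref{main}. Let $\omega=(M,\Phi)$ be given by Proposition \ref{smooth}. By Proposition \ref{homog} it suffices to show that every $J_\xi$ has degree at most one. Suppose not. Since $J_\xi$ is odd, its degree $m$ is then at least $3$, and its top harmonic is a nonzero conformal Killing tensor $\sigma$ of rank $m$ on $M$. For $g\in G$ let $x(g)=\pi\Phi^{-1}(gw_0)$, which is the base point of $g^{-1}\omega$, and put
$$\varphi(g)=\log\|\sigma\|_{x(g)} .$$
By \eqref{growth},
\begin{equation}\label{upper}
\varphi(g)\leq C+2d(o,go).
\end{equation}
Fix $R>\max(4,R_0)$, and let
$$\Delta(g)=\int_G\varphi(gh)\,d\mu_R(h)-\varphi(g).$$
This function is bounded, because $\log\|\sigma\|_x$ and $\Phi^{-1}$ are Lipschitz.

We claim that $\omega_0$ has a neighborhood $U$ such that $\Delta(g)\geq5R/2$ whenever $g^{-1}\omega\in U$. Indeed, suppose $g_i^{-1}\omega\to\omega_0$. Then $(M,x(g_i))$ converges to $(X,o)$, and $x(g_ih)$ converges to $ho$ uniformly for $h$ in compact sets. By the finite type property a subsequence of $\sigma/\|\sigma\|_{x(g_i)}$ converges smoothly on compact sets to a conformal Killing tensor on $X$ of norm one at $o$. By Proposition \ref{model}, $\Delta(g_i)$ has a limit of at least $11R/4$ along this subsequence. This proves the claim.

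Let $g_l=h_1\cdots h_l$, where the $h_i$ are independent with distribution $\mu_R$. The point $g_i^{-1}\omega$ has distribution $\mu_R^{*i}*\delta_\omega$. Every weak limit of the averages of these measures over $0\leq i<l$ satisfies $\mu_R*\nu=\nu$. By Proposition \ref{stationary} the averages therefore converge to the point mass at $\omega_0$, and so
$$\liminf_{l\to\infty}\frac1l\,\mathbb E\,\varphi(g_l)=\liminf_{l\to\infty}\frac1l\sum_{i<l}\mathbb E\,\Delta(g_i)\geq\frac{5R}2 .$$
But $d(o,g_lo)\leq l(R+1)$, so by \eqref{upper} the left side is at most $2(R+1)$. This contradicts $R>4$. Hence $\Phi$ is the differential of an isometry, and by the construction of $\Phi$ that isometry induces the given map of the boundaries. \qed

\medskip

Finally we prove Corollary \ref{mls}. The quasi-isometry from the universal cover $M$ of $Y$ to $X$ induces a $\Gamma$-equivariant homeomorphism $\partial M\to\partial X$. Write $L(\gamma)$ for the translation length of a hyperbolic element $\gamma$, which by hypothesis is the same in both spaces, and $\gamma_\pm$ for its fixed points. If $\gamma$ and $\gamma'$ have no common fixed point, then in either space (see \cite{Ot2})
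$$\lim_{k\to\infty}\big(L(\gamma^k\gamma'^k)-L(\gamma^k)-L(\gamma'^k)\big)
=\ell(\gamma_-,\gamma'_+)+\ell(\gamma'_-,\gamma_+)-\ell(\gamma_-,\gamma_+)-\ell(\gamma'_-,\gamma'_+).$$
Since the limit set is $\partial X$, the pairs $(\gamma_-,\gamma_+)$ are dense in $\partial X\times\partial X$. By continuity the boundary map is M\"obius, and Theorem \ref{main} extends it to an isometry. An isometry is determined by its boundary map, so this one is $\Gamma$-equivariant. It descends to an isometry $Y\to\Gamma\backslash X$ in the given homotopy class. \qed

\begin{thebibliography}{CDKR}

\bibitem[Ba]{Ba} V. Bangert, \emph{Manifolds with geodesic chords of constant length}, Math. Ann. 265 (1983), 273--281.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

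\bibitem[Bi1]{Bi1} K. Biswas, \emph{On Moebius and conformal maps between boundaries of CAT$(-1)$ spaces}, Ann. Inst. Fourier 65 (2015), 1387--1422.

\bibitem[Bi2]{Bi2} K. Biswas, \emph{Moebius rigidity for simply connected, negatively curved surfaces}, arXiv preprint (2018).

\bibitem[Bi3]{Bi3} K. Biswas, \emph{Moebius rigidity for compact deformations of negatively curved manifolds}, arXiv preprint (2018).

\bibitem[Bo]{Bo} M. Bourdon, \emph{Sur le birapport au bord des CAT$(-1)$-espaces}, Publ. Math. IH\'ES 83 (1996), 95--104.

\bibitem[BCEG]{BCEG} T. Branson, A. \v Cap, M. Eastwood and A. R. Gover, \emph{Prolongations of geometric overdetermined systems}, Internat. J. Math. 17 (2006), 641--664.

\bibitem[CDKR]{CDKR} M. Cowling, A. Dooley, A. Kor\'anyi and F. Ricci, \emph{$H$-type groups and Iwasawa decompositions}, Adv. Math. 87 (1991), 1--41.

\bibitem[Cr1]{Cr1} C. B. Croke, \emph{A synthetic characterization of the hemisphere}, arXiv preprint (2004); Proc. Amer. Math. Soc. 136 (2008).

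\bibitem[Cr2]{Cr2} C. B. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990), 150--169.

\bibitem[Ea]{Ea} M. Eastwood, \emph{Higher symmetries of the Laplacian}, Ann. of Math. 161 (2005), 1645--1665.

\bibitem[Fu]{Fu} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963), 377--428.

\bibitem[GR]{GR} A. Gogolev and F. Rodriguez Hertz, \emph{Smooth rigidity for higher dimensional contact Anosov flows}, arXiv preprint (2022).

\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. 9 (1999), 90--140.

\bibitem[Jo]{Jo} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988), 187--193.

\bibitem[KR]{KR} B. Kostant and S. Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. 93 (1971), 753--809.

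\bibitem[NZ]{NZ} A. Nevo and R. J. Zimmer, \emph{Homogenous projective factors for actions of semi-simple Lie groups}, Invent. Math. 138 (1999), 229--252.

\bibitem[Ot1]{Ot1} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990), 151--162.

\bibitem[Ot2]{Ot2} J.-P. Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana 8 (1992), 441--456.

\bibitem[PS]{PS} G. P. Paternain and M. Salo, \emph{Carleman estimates for geodesic X-ray transforms}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem[Si]{Si} C. L. Siegel, \emph{Meromorphe Funktionen auf kompakten analytischen Mannigfaltigkeiten}, Nachr. Akad. Wiss. G\"ottingen (1955), 71--77.

\end{thebibliography}

\end{document}
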